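\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
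\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}

\title[Big $R=\mathbf{T}$ theorems for unitary groups]{Big $R=\mathbf{T}$ theorems for unitary groups with singular local deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unrestricted polarized deformation ring of a mod~$p$ Galois representation of a CM field equals the big Hecke algebra of a definite unitary group, under the usual hypotheses for automorphy lifting. The rank is arbitrary, $p$ may be split, inert or ramified, and the local deformation rings may be singular. The ring is a reduced complete intersection of the expected dimension, and forms of any fixed level at~$p$ are Zariski dense in its rigid generic fibre. We also find the Gelfand--Kirillov dimension of every Hecke eigenspace.
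\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}

Let $F$ be a CM field whose maximal totally real subfield $F^+$ has degree $d>1$. Let $G/F^+$ be a unitary group in $n\geq 2$ variables, split by~$F$, which is compact at the infinite places and quasi-split at the finite ones. Such a group exists if $n$ is odd or $4\mid nd$. Choose a prime~$p$ and a finite set $S$ of finite places of~$F^+$ containing the $p$-adic places and those ramified in~$F$. Fix hyperspecial subgroups outside~$S$, and call a compact open subgroup $U^p\subset G(\bA_{F^+}^{\infty,p})$ with these components a \emph{tame level}. Let $E/\bQ_p$ be a large finite extension with integers~$\cO$, uniformizer~$\varpi$ and residue field~$\bF$. The $p$-adic automorphic forms of tame level~$U^p$ are the continuous functions on
\[
X(U^p):=G(F^+)\backslash G(\bA_{F^+}^\infty)/U^p .
\]

Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\bA_F)$, unramified outside~$S$. Let $r_\pi$ be its $p$-adic Galois representation, and suppose that the reduction $\bar r$ is absolutely irreducible. Then $\bar r$ determines a maximal ideal $\fm$ of the Hecke algebra at the split places outside~$S$, and a completed local Hecke algebra $\bT(U^p)$ acting faithfully on $C(X(U^p),\cO)_\fm$. There is a surjection
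\[
R\longrightarrow \bT(U^p),
\]
where $R$ classifies polarized deformations of $\bar r$ unramified outside~$S$, with no condition at the places in~$S$. A basic expectation of the $p$-adic Langlands programme is that this map is an isomorphism for small~$U^p$, so that every such deformation is $p$-adically automorphic. This expectation is one of the main motivations for computing Gelfand--Kirillov dimensions of Hecke eigenspaces \cite{GN}, as is done for $\GL_2$ and its inner forms in \cite{BHHMS,HW,DLH}. We prove it under the hypotheses of the automorphy lifting theorem of \cite{BLGGT}.

\begin{thm}\label{main}
Suppose that
\begin{enumerate}
\item $p>2(n+1)$, $\zeta_p\notin F$, and $\bar r|_{\Gal_{F(\zeta_p)}}$ is absolutely irreducible;
\item $r_\pi$ is potentially diagonalizable at the places above~$p$.
\end{enumerate}
Then the following hold for every sufficiently small tame level~$U^p$.
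\begin{enumerate}
\item[(a)] The map $R\to\bT(U^p)$ is an isomorphism. The ring $R$ is a reduced, $\cO$-flat complete intersection of dimension $1+dn(n+1)/2$.
\item[(b)] For every compact open $U_p\subset G(F^+\otimes\bQ_p)$, the classical eigenforms of level $U^pU_p$ and arbitrary weight are Zariski dense in the rigid generic fibre of $\Spf R$.
\item[(c)] The smooth representation $C(X(U^p),\bF)[\fm]$ has Gelfand--Kirillov dimension $dn(n-1)/2$. So does the Banach representation $C(X(U^p),E)_\fm[\fp]$, for every maximal ideal $\fp$ of $R[1/p]$. In particular, all of these are nonzero.
\end{enumerate}
\end{thm}

Nothing is assumed about the decomposition of $p$ or of $S$ in~$F$, and no genericity is required of~$\bar r$. Part~(a) answers the polarized form of Mazur's question on the dimension of deformation rings for these~$\bar r$. When $F/F^+$ is unramified above~$p$ and $U_p$ is hyperspecial, part~(b) is the density conjectured by Chenevier \cite[Conjecture~1.15]{Che}.

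\begin{rmk}
Results of this type go back to Gouv\^ea--Mazur \cite{GM} and B\"ockle \cite{Boc}. The infinite fern shows, under various assumptions, that classical points are dense in \emph{some} components of the deformation space \cite{Che,HMS,HS}. Allen \cite{All} reaches \emph{every} component, assuming that the $p$-adic places split in $F/F^+$ and that $\Hom_{\Gal_{F_w}}(\bar r,\bar r(1))=0$ for all $w\mid p$. The second condition makes the local lifting rings regular, and it always fails when $\zeta_p\in F_w$. Allen points out that his intersection argument breaks down without it. Gee--Newton \cite{GN} obtain big $R=\bT$ from a conjectural bound on Gelfand--Kirillov dimension. They also need regular local rings, in order to apply miracle flatness.
\end{rmk}

Here is an outline of the proof. Put $N:=dn(n-1)/2$, and let $M$ be the completed homology of $X(U^p)$, localized at~$\fm$. The central point is the formula
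\begin{equation}\label{formula}
\dim M/\fp M=\dim R/\fp+N\qquad\text{for all }\fp\in\Spec R .
\end{equation}
It shows that $M$ is supported on all of $\Spec R$. Since $\dim M=1+dn^2$, it also bounds $\dim R$ from above. There are two steps.

The first is the inequality $\dim M/\fm M\leq N$, proved in Section~\ref{Iwasawa}. By \cite{DPS}, the centre of the enveloping algebra acts on analytic vectors through the Sen polynomials. Sorgdrager \cite{Sor} had the idea of taking symbols of Casimir elements at radii close to~$1$, and of showing that the associated graded modules are then torsion free. He used it to bound the dimension of Banach representations of $\GL_2$ and of quaternion units, and we understand that his thesis \cite{SorT} treats families in that case. We follow this idea, with radii chosen so that the symbols say that a certain matrix polynomial is nilpotent. The first and last coefficients of this polynomial are related by Frobenius. In Appendix~\ref{appendix} we bound the dimension of the variety of such polynomials by an isotropy argument, modelled on those of Laumon \cite{Lau} and Ginzburg \cite{Gin} for the global nilpotent cone.

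The second step, in Section~\ref{equidim}, replaces miracle flatness. Over a singular ring, a Cohen--Macaulay module with small special fibre need not be flat. We show that its fibres nevertheless all have the same dimension. The argument adapts the persistence of solid modules \cite{Hoc} to modules over an Iwasawa algebra. In Section~\ref{global} we apply it to a patched module and obtain~\eqref{formula}.

\begin{rmk}
We do not treat division algebras at~$p$. Nor do we prove the further expectation, recalled in \cite{DLH}, that the eigenspaces in~(c) depend only on the local Galois representations.
\end{rmk}

\subsection{Notation and preliminaries.}
Throughout, $p>2(n+1)$ and $\val(p)=1$. We put $N^+:=dn(n+1)/2$, so that $N+N^+=dn^2$. A \emph{coefficient ring} is a complete Noetherian local $\cO$-algebra $A$ with residue field~$\bF$, and $\fm_A$ is its maximal ideal.

\subsubsection{Unitary groups at $p$.}\label{basis}
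Let $v\mid p$ be a place of~$F^+$ and put $L_v:=F\otimes_{F^+}F_v^+$. As $G$ is quasi-split at~$v$, the Lie algebra of $G(F_v^+)$ is
\[
\fg_v=\{X\in M_n(L_v):X^\dagger=-X\},\qquad X^\dagger:=J\,{}^t\overline{X}J,
\]
where $J$ is the antidiagonal matrix of ones. Choose a generator $\varpi_v$ of the Jacobson radical of $\cO_{L_v}$ with $\overline{\varpi}_v=s_v\varpi_v$, where $s_v=-1$ if $v$ ramifies in~$F$ and $s_v=1$ otherwise. Write $p=u_v\varpi_v^{e_v}$, so that $u_v\in\cO_{F_v^+}^\times$. Put $k_v:=\cO_{L_v}/\varpi_v$ and
\[
\fv_{v,i}:=\{Y\in M_n(k_v):Y^\dagger=-s_v^iY\}.
\]
For $0\leq i<e_v$, lift an $\bF_p$-basis of $\fv_{v,i}$ to matrices $Y_{v,i,a}\in M_n(\cO_{L_v})$ satisfying the same equation. The elements $Z_j:=\varpi_v^iY_{v,i,a}$, indexed by triples $j=(v,i,a)$, form a $\bQ_p$-basis of $\fg:=\bigoplus_{v\mid p}\fg_v$.

Let $(x_j)$ be the dual basis for the form $\sum_v\Tr_{F_v^+/\bQ_p}\tr(XY)$, multiplied by a large power of~$p$. Then $H:=\exp(\bigoplus\bZ_px_j)$ is a uniform open subgroup of $G(F^+\otimes\bQ_p)$ with commutators in $H^{p^2}$, and we may take it as small as we like. Put $\Lambda:=\cO\ps{H}$ and $b_j:=\exp(x_j)-1$. After ordering the indices, the elements of $\Lambda$ are the series $\sum c_\alpha b^\alpha$ with $c_\alpha\in\cO$. The distribution algebra $D(H)$ consists of those series over~$E$ that converge on the open unit polydisc. It is faithfully flat over $\Lambda[1/p]$, and it contains $U(\fg_E)$, with $x_j=\log(1+b_j)$; see \cite{ST}.

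\subsubsection{Dimension.}
Let $A$ be a coefficient ring and $\fn$ the maximal ideal of $A\ps{H}$. The ring $\gr_\fn A\ps{H}$ is commutative and Noetherian. For a finitely generated $A\ps{H}$-module~$L$, let $\dim L$ be the degree of the Hilbert--Samuel polynomial $k\mapsto\operatorname{length}(L/\fn^kL)$, with $\dim 0=-\infty$. The following properties are standard; see \cite{Bjo} and \cite[Appendix~A]{GN}.
\begin{enumerate}
\item[(D1)] The dimension of an extension is the maximum of the dimensions of its two ends. It does not change on restricting scalars along a map $A'\to A$ of coefficient rings, if $L$ remains finitely generated.
\item[(D2)] If $x\in\fm_A$, then $\dim L/xL\geq\dim L-1$, with equality if $x$ is injective on~$L$.
\item[(D3)] If $A$ is a power series ring over~$\cO$ and $L$ has projective dimension at most~$i$, then every nonzero submodule of~$L$ has dimension at least $\dim A+\dim H-i$.
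\end{enumerate}
For an arbitrary module we take the supremum over its finitely generated submodules. The Gelfand--Kirillov dimension of an admissible smooth $\bF$-representation is the dimension of its dual. That of an admissible Banach representation is the Gelfand--Kirillov dimension of the reduction of an $H$-stable unit ball.

\section{Iwasawa modules with an infinitesimal character.}\label{Iwasawa}

\subsection{Weighted valuations.}
Let $y$ be a finite set of central variables and put $\Lambda':=\Lambda\ps{y}$. For $j=(v,i,a)$ define
\[
\omega_j:=\frac{p}{p-1}-\frac{i}{e_v}\in\Bigl(\frac1{p-1},\frac p{p-1}\Bigr].
\]
For an integer $m\geq1$ define
\[
w_m\Bigl(\sum c_{\alpha,\delta}\,b^\alpha y^\delta\Bigr):=\min_{\alpha,\delta}\Bigl\{\val(c_{\alpha,\delta})+p^{-m}\Bigl(\sum_j\omega_j\alpha_j+|\delta|\Bigr)\Bigr\}.
\]
This function takes values in a discrete set, and $\Lambda'$ is complete for it. We extend it to $\Lambda'[1/p]$, and to free modules by taking the minimum over coordinates.

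\begin{lemma}\label{graded}
The function $w_m$ defines a ring filtration. Its graded ring $\gr_m\Lambda'$ is the commutative polynomial ring $\bF[\epsilon,\beta,y]$ on the symbols $\epsilon,\beta_j,y$ of $\varpi,b_j,y$.
\end{lemma}

\begin{proof}
Give $\varpi$, the $b_j$ and the $y$ their weights under~$w_m$. Let $\mathrm{Fil}^s$ be the closed $\cO$-span of all words in these elements of total weight at least~$s$. This is a ring filtration. The commutator $[b_i,b_j]$ is a unit times $h-1$ for some $h\in H^{p^2}$. Modulo~$p$, the element $h-1$ is a series in the $b_k^{p^2}$ with no constant term. So its filtration degree is at least
\[
\min\Bigl\{1,\frac{p^{2-m}}{p-1}\Bigr\}>\frac{2p^{1-m}}{p-1}\geq w_m(b_i)+w_m(b_j).
\]
The graded ring is therefore commutative, and is spanned by ordered monomials. By successive approximation $\mathrm{Fil}^s=\{w_m\geq s\}$, and the lemma follows.
\end{proof}

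By continuity, $D(H)$ is a subring of the $w_m$-completion of $\Lambda'[1/p]$. The filtration induced on $\Lambda'/\varpi$ is independent of~$m$ up to scaling, and we write $\gr$ for the associated graded. The next lemma is a variant of a result of \cite{Sor}.

\begin{lemma}\label{Groebner}
Let $\cK\subset\Lambda'^r$ be a submodule with $p$-torsion free quotient, and let $\overline\cK$ be its image in $(\Lambda'/\varpi)^r$. For all large~$m$,
\[
\gr_m(\cK[1/p])=\bF[\epsilon^{\pm1}]\otimes_\bF\gr\overline\cK .
\]
\end{lemma}

\begin{proof}
Choose finitely many $\kappa_i\in\cK$ such that the symbols of their reductions generate $\gr\overline\cK$. For large~$m$ we have $w_m(\kappa_i)<\val(\varpi)$, and then $\kappa_i$ has the same symbol as its reduction. This gives the inclusion~$\supset$.

Choose a set of monomial vectors mapping to a basis of $\bF[\beta,y]^r/\gr\overline\cK$. Let $\mathcal S\subset\Lambda'^r$ be the closed $\cO$-span of the corresponding ordered monomials. Then $\mathcal S\cap\cK=0$. Indeed, a nonzero element could be divided by~$\varpi$ until its reduction was nonzero, and the symbol of this reduction would contradict the choice of the monomials.

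By successive approximation, every $\kappa\in\cK$ can be written as $\sum a_i\kappa_i+s$, where $s\in\mathcal S$ and each term has valuation at least $w_m(\kappa)$. Then $s\in\mathcal S\cap\cK=0$. So the symbol of~$\kappa$ lies in $\bF[\epsilon]\otimes\gr\overline\cK$.
\end{proof}

\subsection{Symbols of Casimir elements.}
Let $v\mid p$, and let $\tau:L_v\to E$ be a $\bQ_p$-algebra homomorphism. Define
\[
\Xi_\tau:=\sum_{j=(v,i,a)}\tau(Z_j)\,x_j\in M_n(U(\fg_E)),\qquad z_{\tau,l}:=\tr(\Xi_\tau^l).
\]
The tensor $\sum Z_j\otimes x_j$ is invariant, so $z_{\tau,l}$ lies in the centre $Z(\fg_E)$ of $U(\fg_E)$. Consider the matrix polynomial
\begin{equation}\label{xi}
\xi_{v,m}(t):=\sum_{i=0}^{e_v-1}t^i\sum_aY_{v,i,a}\otimes\beta_{v,i,a}^{p^m}+t^{e_v}\sum_au_vY_{v,0,a}\otimes\beta_{v,0,a}^{p^{m-1}}
\end{equation}
with coefficients in $M_n(k_v)\otimes_{\bF_p}\bF[\beta]$. Write $\xi_{\tau,m}(t)\in M_n(\bF[\beta,t])$ for its image under the map $k_v\to\bF$ induced by~$\tau$.

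\begin{lemma}\label{symbol}
We have $w_m(p^{lm}z_{\tau,l})\geq lp/(p-1)$. The class of $p^{lm}z_{\tau,l}$ in this degree is $\tr\bigl(\xi_{\tau,m}(\theta)^l\bigr)$, where $\theta\in\bF[\epsilon]$ is the symbol of $\tau(\varpi_v)$.
\end{lemma}

\begin{proof}
The smallest valuation in the series $\log(1+b_j)$ occurs among the terms $b_j^{p^k}/p^k$, which have valuation $\omega_jp^{k-m}-k$. If $i>0$ the minimum is attained only at $k=m$. If $i=0$ it is attained at $k=m$ and $k=m-1$. Thus $w_m(p^mx_j)=\omega_j$, and the leading part of $p^mx_j$ is $b_j^{p^m}$ in the first case and $b_j^{p^m}+pb_j^{p^{m-1}}$ in the second.

Now $\tau(\varpi_v)^i$ has valuation $i/e_v$, and $p=\tau(u_v)\tau(\varpi_v)^{e_v}$. So the entries of $p^m\Xi_\tau$ have valuation at least $p/(p-1)$, and the class of this matrix in that degree is $\xi_{\tau,m}(\theta)$. Conclude by Lemma~\ref{graded}.
\end{proof}

\subsection{A bound for the special fibre.}
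Let $A$ be a coefficient ring, and let $a_1,\dots,a_s$ generate~$\fm_A$. Let $M$ be an $A\ps{H}$-module which is finite free over~$\Lambda$. The $a_i$ act by topologically nilpotent matrices over~$\Lambda$. Hence any series $\zeta\in E\ps{T_1,\dots,T_s}$ that converges on the open unit polydisc defines an endomorphism $\zeta(a)$ of $D(H)\otimes_\Lambda M$.

\begin{defn}
We say that $M$ \emph{has an infinitesimal character over~$A$} if every $z\in Z(\fg_E)$ acts on $D(H)\otimes_\Lambda M$ as $\zeta(a)$ for some such~$\zeta$.
\end{defn}

\begin{prop}\label{bound}
If $M$ has an infinitesimal character over~$A$, then $\dim M/\fm_AM\leq N$.
\end{prop}

\begin{proof}
We first enlarge $M$ so that the series $\zeta$ become bounded, while keeping $M/\fm_AM$ as a quotient. By the Artin--Rees lemma for centrally generated ideals, there is $c\geq1$ such that
\begin{equation}\label{AR}
pM\cap\fm_A^{k+c}M\subset p\,\fm_A^{k+1}M\qquad\text{for all }k\geq0 .
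\end{equation}
Introduce a variable $y_\gamma$ for each multi-index with $|\gamma|=c$, and let it act on $M[1/p]$ as $a^\gamma/p$. Put
\[
M_1:=\Lambda[y]M=\sum_{k\geq0}p^{-k}\fm_A^{ck}M .
\]
We claim that $M\cap(y)M_1\subset\fm_AM$. Write an element of the left side as $f=\sum_{k=1}^Kp^{-k}f_k$ with $f_k\in\fm_A^{ck}M$. Then $f_K\in pM$, so $f_K/p\in\fm_A^{c(K-1)+1}M$ by~\eqref{AR}. If $K=1$ this is the claim. If $K>1$, we absorb $f_K/p$ into $f_{K-1}$ and use induction.

Let $M'$ be the $(y)$-adic completion of~$M_1$. It is $p$-torsion free, since completion is exact on finitely generated $\Lambda[y]$-modules. By the claim, $M'/(\varpi,y)M'$ surjects onto $M/\fm_AM$. A basis $\mathbf e_1,\dots,\mathbf e_r$ of~$M$ gives a presentation $M'=\Lambda'^r/\cK$.

Let $z=z_{\tau,l}$ with $1\leq l\leq n$, and let $\zeta=\sum c_\gamma T^\gamma$ be a series through which it acts. Since $\zeta$ converges on the open polydisc, there is an integer $C$ with $\val(c_\gamma)+\lfloor|\gamma|/c\rfloor\geq-C$ for all~$\gamma$. Every truncation $\zeta_k$ of~$\zeta$ then satisfies $\zeta_k(a)\mathbf e_i\in p^{-C}M_1$. Viewed in $\Lambda[1/p]^r\subset\Lambda'[1/p]^r$, the vector $\zeta_k(a)\mathbf e_i$ therefore lies in $\cK[1/p]+p^{-C}\Lambda'^r$. It converges to $z\mathbf e_i$ for each~$w_m$. So for every~$m$ there is $\kappa\in\cK[1/p]$ with
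\[
w_m(z\mathbf e_i-\kappa)\geq-C .
\]
The constant $C$ does not depend on~$m$.

Take $m$ so large that Lemma~\ref{Groebner} applies and that $lm-C>lp/(p-1)$ for all the finitely many pairs $(\tau,l)$. Lemmas~\ref{Groebner} and~\ref{symbol} give
\[
\tr\bigl(\xi_{\tau,m}(\theta)^l\bigr)\mathbf e_i\in\bF[\epsilon^{\pm1}]\otimes\gr\overline\cK .
\]
Here $\theta$ is a monomial of positive degree in~$\epsilon$. Hence each coefficient of the polynomial $\tr(\xi_{\tau,m}(t)^l)$ in~$t$ annihilates $\gr(M'/\varpi)$. It therefore annihilates $\gr(M/\fm_AM)$, formed with the quotient filtration.

Every homomorphism $k_v\to\bF$ comes from some~$\tau$, and $p>n$. So $\xi_{v,m}(t)$ is nilpotent at each $\overline\bF$-point of the support of $\gr(M/\fm_AM)$ in $\Spec\bF[\beta]$. By~\eqref{xi}, the morphism $\beta\mapsto(\xi_{v,m})_v$ is injective on $\overline\bF$-points, and it maps this support into the product of the varieties $\mathcal Y_v$ of Proposition~\ref{nilpotent}. The support thus has dimension at most~$N$. Finally, our filtration and the $\fn$-adic filtration bound each other linearly, so their Hilbert functions have the same order of growth.
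\end{proof}

\section{Galois deformation rings.}\label{Galois}

From now on we assume hypotheses (1) and~(2) of Theorem~\ref{main}. Let $\cG_n$ be the group scheme of \cite[\S2.1]{CHT}. Let $\mu:=\chi_{\mathrm{cyc}}^{1-n}\delta^n$, where $\delta$ is the quadratic character of $F/F^+$. The representation $r_\pi$ extends to a totally odd homomorphism $\Gal_{F^+,S}\to\cG_n(\cO)$ with multiplier~$\mu$; see \cite[Theorem~2.1.1]{BLGGT}. We use the same letters $r_\pi$ and~$\bar r$ for the extension and its reduction. The ring $R$ is the universal deformation ring of~$\bar r$ with multiplier~$\mu$. We write $\ad$ for the adjoint action on~$\mathfrak{gl}_n$.

Put $h^i:=\dim H^i(\Gal_{F^+,S},\ad\bar r)$. Then $h^0=0$, and the invariants of each complex conjugation on $\ad\bar r$ have dimension $n(n-1)/2$. Obstruction theory and the global Euler characteristic formula give
\begin{equation}\label{presentation}
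R\cong\cO\ps{T_1,\dots,T_{h^1}}/(f_1,\dots,f_{h^2}),\qquad h^1-h^2=N^+ .
\end{equation}

\subsection{Local deformation rings.}
For $v\in S$ let $R_v$ be the universal lifting ring of $\bar r|_{\Gal_{F_v^+}}$ with multiplier~$\mu$. We use the following known results.
\begin{itemize}
\item If $v\nmid p$, then $R_v$ is $\cO$-flat and equidimensional of dimension $1+n^2$. See \cite{DHKM} and \cite[\S3.1]{Zhu}.
\item If $v\mid p$, then $R_v$ is $\cO$-flat and equidimensional of dimension $1+n^2+n^2[F_v^+:\bQ_p]$, and $R_v[1/p]$ is normal. Composition with $\cG_n\to\cG_n/\SL_n$ induces a bijection on irreducible components of lifting rings. See \cite[Theorems~1.1 and~1.2]{PQ}.
\end{itemize}
Fixing the multiplier is harmless here: since $p$ is odd, any lift has a unique central twist with multiplier~$\mu$ and the same reduction.

We take $E$ so large that all these components are geometrically irreducible. Then $R^\loc:=\widehat\bigotimes_{v\in S}R_v$ has dimension $1+n^2|S|+dn^2$, and its components are the products of components of the~$R_v$ \cite[Lemma~3.3]{BLGHT}.

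\subsection{Automorphic points.}
Call $x:R\to\overline\bQ_p$ \emph{automorphic} if $r_x|_{\Gal_F}\cong r_{\pi'}$ for a regular algebraic, conjugate self-dual, cuspidal~$\pi'$. Such a $\pi'$ is unramified outside~$S$. A choice of framings gives a point of~$R^\loc$, and the components containing it do not depend on the choice.

\begin{prop}\label{smooth}
Let $x$ be automorphic. Then $R^\loc$ is regular at the image of~$x$, and $R$ is regular at~$x$.
\end{prop}

\begin{proof}
The Weil--Deligne representation of $r_{\pi'}$ is pure at every finite place~$w$, including those above~$p$ \cite{Car1,Car2}. So there is no nonzero $\Gal_{F_w}$-map $r_{\pi'}\to r_{\pi'}(1)$. By Tate duality and restriction, $H^2(F_v^+,\ad r_x)=0$ for all $v\in S$. This proves the first assertion.

It also shows, by the local Euler characteristic formula, that $H^1/H^1_f$ vanishes for $v\nmid p$. For $v\mid p$ this quotient has dimension $[F_v^+:\bQ_p]n(n+1)/2$, since the Hodge--Tate weights are regular.

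As $p>n$, Clifford theory shows that $\bar r$ stays absolutely irreducible on $\Gal_{F(\zeta_{p^\infty})}$. The main theorem of \cite{Tho22} states that $H^1_f(F^+,\ad r_x)=0$ whenever $r_{\pi'}$ is irreducible on this subgroup. Hence the tangent space $H^1(\Gal_{F^+,S},\ad r_x)$ of $R[1/p]$ at~$x$ has dimension at most~$N^+$. By~\eqref{presentation} the local ring at~$x$ has dimension at least~$N^+$, so it is regular.
\end{proof}

\begin{prop}\label{components}
Every irreducible component of $\Spec R^\loc$ contains the image of an automorphic point.
\end{prop}

\begin{proof}
The group $\bar r(\Gal_{F(\zeta_p)})$ is adequate, by the appendix to \cite{Tho12}. We use the theorem on change of weight and level \cite[Theorem~4.4.1]{BLGGT}, in the form of \cite[\S5]{BG}, which allows places that do not split in~$F$. It says the following. Choose a component of $R_v[1/p]$ for each $v\in S$ prime to~$p$, and a potentially diagonalizable component of a potentially crystalline lifting ring of regular weight for each $v\mid p$. Then some automorphic point lies on all the chosen components.

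For $v\mid p$, the components of $R_v[1/p]$ are disjoint. So it suffices to show that each contains a potentially diagonalizable point of regular weight. For a coefficient ring~$A$, let $\mathcal Z(A)$ be the group of continuous cocycles $\Gal_{F_v^+}\to1+\fm_A$, for the action through~$\delta$. The functor $\mathcal Z$ is represented by the completed group ring of a finitely generated $\bZ_p$-module. Thus each of its components contains a point of finite order.

The lifts of $\bar r$ modulo~$\SL_n$ with multiplier~$\mu$ form a $\mathcal Z$-torsor. Twisting a $\cG_n$-valued lift by $\psi\in\mathcal Z$ changes its image in this torsor by~$\psi^n$, and $p\nmid n$. So the twists of $r_\pi|_{\Gal_{F_v^+}}$ by cocycles of finite order meet every component of~$R_v$. These twists are potentially diagonalizable and of regular weight.
\end{proof}

This is the only place where hypothesis~(2) is used.

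\section{An equidimensionality theorem.}\label{equidim}

In this section $A$ is a coefficient ring with maximal ideal~$\fm_A$, and $L$ is a finitely generated $A\ps{H}$-module with $\dim L/\fm_AL\leq N$. We write $H^i_\fm$ for local cohomology at the maximal ideal, and $(-)^\vee$ for the Matlis dual.

\subsection{Upper bounds.}

\begin{lemma}\label{upper}
If a subquotient $Q$ of~$L$ is killed by an ideal $I\subset A$, then $\dim Q\leq\dim A/I+N$.
\end{lemma}

\begin{proof}
By Artin--Rees, $Q/\fm_A^kQ$ is a subquotient of $L/\fm_A^{k'}L$ for some~$k'$. The latter has a finite filtration by quotients of $L/\fm_AL$, so $\dim Q/\fm_A^kQ\leq N$ for all~$k$. Now apply (D2) to a system of parameters of~$A/I$.
\end{proof}

\begin{lemma}\label{drop}
Let $\fp$ be a prime of~$A$ and $h:=\dim A/\fp$. Then
\[
\dim\bigl(H^h_\fm(A/\fp)\otimes_AL\bigr)\leq\dim L/\fp L-h .
\]
\end{lemma}

\begin{proof}
The module on the left is obtained from $L/\fp L$ by applying the functors $Q\mapsto\operatorname{coker}(Q\to Q[1/x])$ in turn, as $x$ runs through a system of parameters of~$A/\fp$. It suffices to show that each functor lowers the dimension. They commute with filtered colimits, so we may take $Q$ finitely generated. Let $Q'$ be the image of~$Q$ in $Q[1/x]$. The cokernel is a union of modules $Q'/x^kQ'$, and these have dimension $\dim Q'-1$ by~(D2).
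\end{proof}

\subsection{Lower bounds.}

\begin{thm}\label{fibres}
Let $P\to A$ be a map of coefficient rings, with $P$ a power series ring over~$\cO$. Suppose that $L$ is finite free over $P\ps{H}$, and that
\[
\dim A+N=\dim P+\dim H .
\]
Let $\fq$ be a prime of~$A$ for which there is $t\in A$ with $t\fq=0$ and $tL\neq0$. Then
\[
\dim L/\fp L=\dim A/\fp+N\qquad\text{for every prime }\fp\supset\fq .
\]
\end{thm}

\begin{proof}
Put $D:=\dim A$. Call an $A$-module $Q$ \emph{small} if $\dim(Q\otimes_AL)<N$. Small modules are stable under quotients, extensions and arbitrary direct sums.

We first show that every system of parameters $x_1,\dots,x_D$ of~$A$ is $L$-regular. Suppose that $x_1,\dots,x_i$ is $L$-regular. Then $L_i:=L/(x_1,\dots,x_i)L$ has projective dimension at most~$i$ over $P\ps{H}$. By~(D3), its nonzero submodules have dimension at least $D+N-i$. By Lemma~\ref{upper}, the kernel of $x_{i+1}$ on~$L_i$ has dimension at most $D+N-i-1$. So this kernel vanishes, as required. The case $i=D$ also shows that every nonzero submodule of~$L_D$ has dimension~$N$.

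Apply this to the sequences $x^k=(x_1^k,\dots,x_D^k)$. By regularity, the transition maps in $H^D_\fm(L)=\varinjlim L/(x^k)L$ are injective. Hence every nonzero submodule of $H^D_\fm(L)$ has dimension~$N$. Since $\bigcap_k(x^k)L=0$, multiplication by~$t$ is nonzero on $H^D_\fm(L)$. It factors through
\[
H^D_\fm(L/\fq L)=H^D_\fm(A/\fq)\otimes_AL .
\]
Thus the domain $A':=A/\fq$ has dimension~$D$, and $H^D_\fm(A')$ is not small.

Now let $B:=A/\fp$ and $h:=\dim B$. In view of Lemma~\ref{upper}, it remains to rule out $\dim L/\fp L<h+N$. Suppose this holds. Then $H^h_\fm(B)$ is small by Lemma~\ref{drop}. Its dual is the canonical module of~$B$, which is nonzero and torsion free. Every finitely generated torsion free $B$-module embeds in a finite sum of copies of the canonical module. So the dual of every such module is small.

Let $\fp^{(k)}\subset A'$ be the symbolic powers of $\fp/\fq$. The quotients $\fp^{(k)}/\fp^{(k+1)}$ are torsion free $B$-modules, so each $(A'/\fp^{(k)})^\vee$ is small. As $A'$ is a domain, $\bigcap_k\fp^{(k)}=0$. By Matlis duality, $A'^\vee$ is then the union of the $(A'/\fp^{(k)})^\vee$, and so it is small. But the canonical module of~$A'$ embeds in~$A'$, so $H^D_\fm(A')$ is a quotient of~$A'^\vee$. This is a contradiction.
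\end{proof}

\section{Global applications.}\label{global}

\subsection{Algebraic modular forms.}
For a tame level $U^p$ put $M:=\cO\ps{X(U^p)}_\fm$, the dual of $C(X(U^p),\cO)_\fm$. A compact open subgroup $U_p\subset G(F^+\otimes\bQ_p)$ acts on $X(U^p)$ with finitely many orbits and finite stabilizers. Since $H$ is torsion free, $M$ is finite free over~$\Lambda$.

Let $V$ be an irreducible algebraic representation of $\operatorname{Res}_{F^+/\bQ}G$ over~$E$. Then $\Hom_{U_p}(M,V)$ is the $\fm$-part of the space of classical forms of level $U^pU_p$ with values in~$V$. The Hecke algebra acts semisimply on it.

We use base change and descent for~$G$ \cite[Corollaire~5.3, Th\'eor\`eme~5.4]{Lab}, together with \cite[Theorem~2.1.1]{BLGGT}, in the following form.
\begin{itemize}
\item Each eigensystem in $\Hom_{U_p}(M,V)$ is an automorphic point of~$R$. Its Hodge--Tate weights are given by the infinitesimal character of~$V$, up to a fixed sign and shift. As in \cite[\S3.4]{CHT}, this gives the surjection $R\to\bT(U^p)$.
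\item Each automorphic point of~$R$ occurs in such a space once $U^p$ and $U_p$ are small enough.
\end{itemize}

Shrinking $H$ does not change $D(H)\otimes_\Lambda M$, so we may assume that $H\subset U_p$. The next two lemmas follow \cite{DPS}.

\begin{lemma}\label{capture}
As $V$ and $\phi\in\Hom_{U_p}(M,V)$ vary, the induced maps $D(H)\otimes_\Lambda M\to V$ have no common kernel.
\end{lemma}

\begin{proof}
The source equals $D(U_p)\otimes_{\cO\ps{U_p}}M$. Since the stabilizers are finite, $M[1/p]$ is a direct summand of a finite free $\cO\ps{U_p}[1/p]$-module. So it suffices to show that a distribution on~$U_p$ which kills every~$V$ is zero. This holds because regular functions are dense in the locally analytic functions on~$U_p$, a consequence of Amice's theorem; see \cite{DPS}.
\end{proof}

Let $\mathfrak X$ be the rigid generic fibre of $\Spf R$. Generators $a_1,\dots,a_s$ of~$\fm_R$ embed it as a closed subspace of the open unit polydisc. Every analytic function on~$\mathfrak X$ extends to the polydisc, and every Zariski closed subset of~$\mathfrak X$ is cut out by global functions.

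\begin{lemma}\label{infchar}
The module $M$ has an infinitesimal character over~$R$. Consequently $\dim M/\fm_RM\leq N$.
\end{lemma}

\begin{proof}
The coefficients of the Sen polynomials of the universal deformation, at the $p$-adic places of~$F$, are analytic functions on~$\mathfrak X$ \cite{BC,DPS}. Let $z\in Z(\fg_E)$. By the Harish-Chandra isomorphism, there is a polynomial in these coefficients with the following property: for every~$V$, its value at each eigensystem in $\Hom_{U_p}(M,V)$ is the scalar by which $z$ acts on~$V$. Extend this function to a series~$\zeta$ on the polydisc. By semisimplicity, $\phi\circ(z-\zeta(a))=0$ for all~$\phi$. So $z=\zeta(a)$ by Lemma~\ref{capture}. The last assertion follows from Proposition~\ref{bound}.
\end{proof}

\subsection{Patching.}
We apply the Taylor--Wiles--Kisin method to~$M$, as in \cite[\S2]{CEGGPS}. We use the auxiliary primes of \cite{Tho12}, with the correction in \cite[\S7]{Tho17}, and impose no condition at the places in~$S$. For a suitable integer~$q$, put
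\[
S_\infty:=\cO\ps{T_1,\dots,T_{q+n^2|S|}},\qquad R_\infty:=R^\loc\ps{T'_1,\dots,T'_{q-N}},
\]
and let $\fa\subset S_\infty$ be the augmentation ideal. The method produces:
\begin{enumerate}
\item a map $S_\infty\to R_\infty$, and an $R_\infty\ps{H}$-module $M_\infty$ which is finite free over $S_\infty\ps{H}$;
\item a surjection $R_\infty\to R$ which kills~$\fa$ and is compatible with restriction to the places in~$S$;
\item an isomorphism $M_\infty/\fa M_\infty\cong M$ of $R_\infty\ps{H}$-modules.
\end{enumerate}
These references assume that the places in~$S$ split in~$F$, but this plays no role in (1)--(3). The auxiliary primes are split and lie outside~$S$, and the Chebotarev argument that produces them is global. The number $q-N$ comes from Poitou--Tate duality and the Euler characteristic formulas over~$F^+$. Since we frame at every place in~$S$, these places contribute nothing to it. The freeness in~(1) uses only that $H$, together with the diamond operators, acts freely on the double coset spaces.

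\subsection{Proof of Theorem~\ref{main}.}
By Proposition~\ref{components}, we can choose an automorphic point on each of the finitely many components of $\Spec R^\loc$. Take $U^p$ small enough that all these points occur in~$M$.

We first prove~\eqref{formula}. By Lemma~\ref{infchar}, the module $M_\infty/\fm_{R_\infty}M_\infty=M/\fm_RM$ has dimension at most~$N$. Moreover,
\[
\dim R_\infty+N=1+n^2|S|+dn^2+q=\dim S_\infty+\dim H .
\]
Let $\fq$ be a minimal prime of~$R_\infty$. One of our chosen points~$x$ lies on the corresponding component, and $R_\infty$ is regular at~$x$ by Proposition~\ref{smooth}. So there is $t\in R_\infty$ with $t\fq=0$ and $t(x)\neq0$. As $x$ occurs in~$M$, we have $tM_\infty\neq0$. Theorem~\ref{fibres} therefore applies to every prime of~$R_\infty$. For the preimage of a prime of~$R$ it gives~\eqref{formula}.

\smallskip
\emph{Proof of (a).} Let $\fp$ be a minimal prime of~$R$. By~\eqref{formula},
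\[
\dim R/\fp\leq\dim M-N=1+N^+ .
\]
Comparing with~\eqref{presentation}, we see that $R$ is a complete intersection of dimension $1+N^+$.

Suppose that $f\in R$ kills~$M$. If $f\notin\fp$, then Lemma~\ref{upper} for the ideal $(\fp,f)$ gives $\dim M/\fp M<\dim R/\fp+N$, contrary to~\eqref{formula}. So the kernel of $R\to\bT(U^p)$ is nilpotent.

By Lemma~\ref{capture} and semisimplicity, an element of~$R$ that vanishes at all automorphic points kills~$M$, and is therefore nilpotent. Hence every component of $\Spec R$ contains an automorphic point. By Proposition~\ref{smooth}, $R$ is generically reduced. It is Cohen--Macaulay, so it is reduced. Thus $R\cong\bT(U^p)$, and this ring is $\cO$-flat because $M$~is.

\smallskip
\emph{Proof of (c).} The dual of $C(X(U^p),\bF)[\fm]$ is $M/\fm_RM$, which has dimension~$N$ by~\eqref{formula}. Now let $\fp\subset R$ come from a maximal ideal of $R[1/p]$. Then $M/\fp M$ has dimension $N+1$, while its $p$-power torsion has dimension at most~$N$ by Lemma~\ref{upper}. So its torsion free quotient has dimension $N+1$. This quotient is dual to the unit ball of $C(X(U^p),E)_\fm[\fp]$, and its reduction has dimension~$N$ by~(D2).

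\smallskip
\emph{Proof of (b).} Let $f$ be an analytic function on~$\mathfrak X$ that vanishes at all eigenforms of level $U^pU_p$. Extend it to a series~$\zeta$ on the polydisc. By Lemma~\ref{capture} and semisimplicity, $\zeta(a)$ kills $D(H)\otimes_\Lambda M$. Let $x\in\mathfrak X$ correspond to the prime~$\fp$. The quotient $D(H)\otimes_\Lambda M/\fp M$ is nonzero, by~(c) and faithful flatness. It is a Hausdorff vector space over the residue field of~$x$, on which $\zeta(a)$ acts as $f(x)$. Hence $f(x)=0$ for every~$x$. \qed

\appendix

\section{Nilpotent matrix polynomials.}\label{appendix}

Fix $v\mid p$, and drop it from the notation $e_v,s_v,u_v,\fv_{v,i}$ of Section~\ref{basis}. Put $k:=\overline\bF$. Let $\varphi:=1\otimes\mathrm{Frob}_p$ act on $\fv_0\otimes_{\bF_p}k$, and note that $\fv_e=\fv_0$.

\begin{prop}\label{nilpotent}
Let $\mathcal Y_v$ be the variety of nilpotent matrix polynomials
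\[
\xi(t)=X_0+X_1t+\dots+X_et^e,\qquad X_i\in\fv_i\otimes_{\bF_p}k,\qquad X_0=\varphi(u^{-1}X_e).
\]
Then $\dim\mathcal Y_v\leq[F_v^+:\bQ_p]\,n(n-1)/2$.
\end{prop}

For $e=1$, this variety is the intersection of the nilpotent bicone of \cite{CM} with the graph of a Frobenius map.

\subsection{The Liouville form.}
The algebra $\mathcal M:=M_n(k_v)\otimes_{\bF_p}k$ is a product of matrix algebras over~$k$. Let $\Tr$ be the sum of their traces. For a field $K\supset k$ and $X\in\mathcal M_K$, the space $[\mathcal M_K,X]$ carries the symplectic form
\[
\langle[A,X],[A',X]\rangle_X:=\Tr(X[A,A'])=\Tr(A[A',X]).
\]
All derivations below are $k$-linear.

\begin{lemma}\label{Liouville}
Let $X\in\mathcal M_K$ be nilpotent, and let $\partial,\partial'$ be derivations of~$K$.
\begin{enumerate}
\item The element $\lambda_X(\partial):=\Tr(X\cdot\partial g\cdot g^{-1})$ is the same for all $g\in\mathcal M_K^\times$ such that $g^{-1}Xg$ is strictly upper triangular.
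\item We have $\partial X\in[\mathcal M_K,X]$, and
\[
\langle\partial X,\partial'X\rangle_X=\partial'\lambda_X(\partial)-\partial\lambda_X(\partial')+\lambda_X([\partial,\partial']).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $g$ by $gb$, with $b$ upper triangular, adds the term $\Tr(g^{-1}Xg\cdot\partial b\cdot b^{-1})$, which is zero. By the Bruhat decomposition, any two choices of~$g$ differ after such replacements by right multiplication by a permutation matrix. This does not change $\partial g\cdot g^{-1}$, and (1) follows.

For~(2), choose $g$ so that $X_J:=g^{-1}Xg$ is in Jordan form, hence constant. Then $\partial X=[\partial g\cdot g^{-1},X]$ and $\lambda_X(\partial)=\Tr(X_Jg^{-1}\partial g)$. Both sides of the formula equal $\Tr(X_J[g^{-1}\partial g,g^{-1}\partial'g])$.
\end{proof}

For a polynomial $\eta$ of degree at most~$e$, write $\eta(\infty)$ for its coefficient of~$t^e$. We extend derivations of~$K$ to $K(t)$ by $\partial t=0$.

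\begin{lemma}\label{polynomial}
Let $\xi\in\mathcal M_K[t]$ be nilpotent of degree at most~$e$, and let $\partial,\partial'$ be derivations of~$K$. There is $\Omega\in K[t]$ of degree at most~$e$ such that
\[
\Omega(a)=\langle\partial\xi(a),\partial'\xi(a)\rangle_{\xi(a)}\qquad\text{for all }a\in k\cup\{\infty\}.
\]
\end{lemma}

\begin{proof}
Each local ring of $K[t]$ at a maximal ideal is a discrete valuation ring stable under~$\partial$. Over such a ring, $\xi$ can be conjugated to a strictly upper triangular matrix, by saturating a flag. So $\lambda_\xi(\partial)$ lies in each of these rings, by Lemma~\ref{Liouville}(1), and is a polynomial.

For $a\in k$, evaluation at $t=a$ commutes with~$\partial$. Hence $\lambda_\xi(\partial)(a)=\lambda_{\xi(a)}(\partial)$. The same argument for $t^{-e}\xi$ at infinity shows that $\lambda_\xi(\partial)$ has degree at most~$e$, and that this equality also holds for $a=\infty$. Now apply Lemma~\ref{Liouville}(2).
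\end{proof}

\subsection{Proof of Proposition~\ref{nilpotent}.}
Let $f$ be the residue degree of~$F_v^+$. Let $\nu\in\{1,2\}$ be the order of~$s$, and put $e':=e/\nu$, so that $e'f=[F_v^+:\bQ_p]$. The map $\sigma(X):=-X^\dagger$ is an involution of the Lie algebra~$\mathcal M$ which preserves the trace form. Put
\[
\fh_0:=\mathcal M^\sigma=\fv_0\otimes k,\qquad\fh:=(\fv_0+\fv_1)\otimes k .
\]
Then $\fh=\fh_0$ if $s=1$, and $\fh=\mathcal M$ if $s=-1$. In both cases $\fh\cong\mathfrak{gl}_n^f$. As $p$ is odd, for $X\in\fh_0$ we have $[\mathcal M,X]\cap\fh_0=[\fh_0,X]$, and $\langle\ ,\ \rangle_X$ is nondegenerate on this space. The same holds for~$\fh$.

Let $K$ be the function field of an irreducible component $\mathcal Y$ of~$\mathcal Y_v$, and let $\xi$ be its generic point. From now on we extend scalars to~$K$. Let $T$ be the space of matrix polynomials
\[
\eta=\partial\xi+[A,\xi],\qquad\partial\in\operatorname{Der}_k(K),\quad A\in\fh_0 .
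\]
We compare two bounds for $\dim_KT$.

The map $\partial\mapsto\partial\xi$ is injective, and its source has dimension $\dim\mathcal Y$. The coordinates of~$X_0$ are $p$-th powers, so $\partial X_0=0$. Evaluation at $t=0$ therefore gives
\begin{equation}\label{Tlower}
\dim T\geq\dim\mathcal Y+\dim[\fh_0,X_0].
\end{equation}

For $\eta,\eta'\in T$, the function $a\mapsto\langle\eta(a),\eta'(a)\rangle_{\xi(a)}$ on $k\cup\{\infty\}$ is given by a polynomial $\Omega$ of degree at most~$e$. This is Lemma~\ref{polynomial} when both come from derivations. When $\eta=[A,\xi]$, we can take $\Omega=\Tr(A\eta')$. We have $\sigma\xi(t)=\xi(st)$, and likewise for $\eta$ and~$\eta'$. So $\Omega$ is a polynomial in~$t^\nu$ of degree at most~$e'$.

Put $a_0:=0$, and choose $a_1,\dots,a_{e'}\in k^\times$ with distinct $\nu$-th powers. By Lagrange interpolation there are nonzero constants~$c_i$, independent of~$\Omega$, such that $\Omega(\infty)=\sum_{i=0}^{e'}c_i\Omega(a_i)$. Hence the image of the evaluation map
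\[
T\longrightarrow[\fh_0,X_e]\oplus[\fh_0,X_0]\oplus\bigoplus_{i=1}^{e'}[\fh,\xi(a_i)]
\]
is isotropic for a symplectic form on the target. The map is injective: an element of its kernel has degree at most~$e$ and vanishes at the $e+1$ points $0$, $a_i$ and~$sa_i$. Since $\dim[\fh,\xi(a_i)]\leq fn(n-1)$, we obtain
\begin{equation}\label{Tupper}
2\dim T\leq\dim[\fh_0,X_e]+\dim[\fh_0,X_0]+e'fn(n-1).
\end{equation}

Finally, in an $\bF_p$-basis of~$\fv_0$, the matrix of $\ad X_0$ is the entrywise $p$-th power of the matrix of $u^{-1}\ad X_e$. So $\dim[\fh_0,X_0]=\dim[\fh_0,X_e]$. Comparing \eqref{Tlower} with~\eqref{Tupper} gives $\dim\mathcal Y\leq e'fn(n-1)/2$. \qed

\begin{thebibliography}{CEGGPS16}

\bibitem[All19]{All} P.~Allen, \emph{On automorphic points in polarized deformation rings}, Amer. J. Math. \textbf{141} (2019).

\bibitem[BLGGT14]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

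\bibitem[BLGHT11]{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris and R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS \textbf{47} (2011).

\bibitem[BG19]{BG} R.~Bellovin and T.~Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory \textbf{13} (2019).

\bibitem[BC08]{BC} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008).

\bibitem[Bj\"o89]{Bjo} J.-E.~Bj\"ork, \emph{The Auslander condition on Noetherian rings}, Lecture Notes in Math. \textbf{1404} (1989).

\bibitem[B\"oc01]{Boc} G.~B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. \textbf{123} (2001).

\bibitem[BHHMS23]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. \textbf{234} (2023).

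\bibitem[Car12]{Car1} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem[Car14]{Car2} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory \textbf{8} (2014).

\bibitem[CEGGPS16]{CEGGPS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\=unas and S.~W.~Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. \textbf{4} (2016).

\bibitem[CM09]{CM} J.-Y.~Charbonnel and A.~Moreau, \emph{Nilpotent bicone and characteristic submodule of a reductive Lie algebra}, Transform. Groups \textbf{14} (2009).

\bibitem[Che11]{Che} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem[CHT08]{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).

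\bibitem[DHKM]{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Moduli of Langlands parameters}, arXiv:2009.06708.

\bibitem[DPS]{DPS} G.~Dospinescu, V.~Pa\v{s}k\=unas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.

\bibitem[DLH26]{DLH} A.~Dotto and B.~V.~Le~Hung, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for inner forms of $\GL_2$}, arXiv:2604.15164.

\bibitem[GN22]{GN} T.~Gee and J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[Gin01]{Gin} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. \textbf{109} (2001).

\bibitem[GM98]{GM} F.~Gouv\^ea and B.~Mazur, \emph{On the density of modular representations}, in Computational perspectives on number theory, Amer. Math. Soc., 1998.

\bibitem[HMS]{HMS} E.~Hellmann, C.~Margerin and B.~Schraen, \emph{Density of automorphic points in deformation rings of polarized global Galois representations}, arXiv:1811.09116.

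\bibitem[HS]{HS} V.~Hernandez and B.~Schraen, \emph{The infinite fern in higher dimensions}, arXiv:2210.10564.

\bibitem[Hoc94]{Hoc} M.~Hochster, \emph{Solid closure}, Contemp. Math. \textbf{159} (1994).

\bibitem[HW22]{HW} Y.~Hu and H.~Wang, \emph{On the mod $p$ cohomology for $\GL_2$: the non-semisimple case}, Camb. J. Math. \textbf{10} (2022).

\bibitem[Lab11]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press, 2011.

\bibitem[Lau88]{Lau} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. \textbf{57} (1988).

\bibitem[PQ]{PQ} V.~Pa\v{s}k\=unas and J.~Quast, \emph{On local Galois deformation rings: generalised reductive groups}, arXiv:2404.14622.

\bibitem[ST03]{ST} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. \textbf{153} (2003).

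\bibitem[Sor26a]{Sor} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[Sor26b]{SorT} R.~Sorgdrager, \emph{Gelfand--Kirillov dimensions and the $p$-adic Langlands program}, PhD thesis, 2026.

\bibitem[Tho12]{Tho12} J.~Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, with an appendix by R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne, J. Inst. Math. Jussieu \textbf{11} (2012).

\bibitem[Tho17]{Tho17} J.~Thorne, \emph{A $2$-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. \textbf{285} (2017).

\bibitem[Tho22]{Tho22} J.~Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.

\bibitem[Zhu]{Zhu} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

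\end{thebibliography}

\end{document}
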